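\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{dhef}[teor]{Definition}
\theoremstyle{remark}
\newtheorem{ehse}[teor]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\pscal#1#2{\langle#1,\,#2\rangle}
\def\Lip{\mathrm{Lip}_1}
\def\W{\mathcal{W}}
\def\T{\mathcal{T}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\len}{len}

\begin{document}

\title[The Monge--Kantorovich system on Lie groups]{Existence and uniqueness of transport densities\\ and optimal maps in arbitrary Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mass transfer theory, Monge--Kantorovich system, sub-Riemannian geometry}

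\begin{abstract}
We study the Monge--Kantorovich system on a connected Lie group, where mass can move only along a left-invariant bracket-generating distribution. For compactly supported sources of class $W^{2,1}$ we prove that the transport density is integrable and unique, and that Monge's problem has a solution. For the quadratic cost and densities of the same class, there is a unique optimal map and the displacement interpolation is absolutely continuous. The results hold in every Carnot group, with no assumption on the step or on singular geodesics.
\end{abstract}

\maketitle

\section{Introduction}

The equilibria of a sandpile, and the transfer of mass at a cost proportional to distance, are both governed by the Monge--Kantorovich system
\begin{equation}\label{f:MK}
\begin{cases}
-\dive\big(v\,D\rho(Xu)\big)=f,\\
\rho(Xu)\le 1,\quad v\ge0,\\
(1-\rho(Xu))\,v=0 .
\end{cases}
\end{equation}
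In the classical setting $X$ is the gradient in $\R^n$, $\rho$ is the gauge of a convex body $K$ of admissible slopes, and $f$ is the source. The unknown $u$ is the profile of the pile, or Kantorovich potential. The unknown $v$ is the thickness of the rolling layer, or transport density. The basic question is whether $v$ is a function, uniquely determined by the data.

For the Euclidean norm, Evans and Gangbo \cite{EG} constructed $v$ for Lipschitz sources and deduced the existence of optimal maps. Integrability and uniqueness for $f\in L^1$ were proved in \cite{Am,DP,FM}, and the open table problem was studied in \cite{CC}. Crasta and Malusa \cite{CM} allowed anisotropic gauges and general boundary data. Their examples isolate two obstructions. Transport paths may \emph{concentrate} on a null set, and then $v$ is only a measure. They may also \emph{branch}, and then $v$ is not unique. In \cite{CM} both are excluded by requiring the geodesics to be segments, so that Bianchini's disintegration formula \cite{Bi} applies.

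We ask what remains true when the geodesics cannot be described at all. The standard example is that of a nonholonomic medium: $\R^n$ is replaced by a Lie group $G$, mass moves only along a left-invariant distribution, and $X$ is the horizontal gradient. Here even the existence of an optimal map has been a problem since the work of Ambrosio and Rigot \cite{AR}; see \cite{Ri}.

For the quadratic cost, optimal maps were found in the Heisenberg group in \cite{AR}. The papers \cite{AL,FR} treat distances that are locally Lipschitz in charts off the diagonal. This covers step two and the structures without singular minimizers. Rank two in dimension four is studied in \cite{Ba}. Absolute continuity of the interpolation was proved in \cite{FJ} for the Heisenberg group, and in \cite{FR} under a semiconcavity assumption. For the distance cost, optimal maps and transport densities in the Heisenberg group are the subject of \cite{DR,CiC}. The metric theories of \cite{BC,CH} assume that geodesics do not branch and that the measure satisfies some contraction estimate.

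None of these tools is available in a general Carnot group. Beyond step two the distance need not be Lipschitz in charts, and the measure contraction property can fail \cite{BR}. Sub-Riemannian minimizers can also branch \cite{MiR}, and they need not be smooth \cite{Ch}.

We show that, whatever individual geodesics do, \emph{a regular source sends no mass along branching or concentrating ones}. On every connected Lie group, with any left-invariant bracket-generating distribution and any $K$ of class $C^{1,1}$, we prove the following for compactly supported data.
\begin{itemize}
\item[-] If $f\in W^{2,1}$ has zero mean, then \eqref{f:MK} has a solution with $v\in L^1$, and $v$ is unique, even among measures (Corollary~\ref{c:sum}).
\item[-] If two densities differ by a function in $W^{2,1}$, Monge's problem for the distance cost has a solution (Theorem~\ref{t:monge}).
\item[-] If both densities are in $W^{2,1}$, the optimal plan for the quadratic cost is unique and is induced by a map. The interpolating measures are absolutely continuous (Theorem~\ref{t:bren}).
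\end{itemize}
To our knowledge, none of these statements was known for an arbitrary Carnot group, even for $C_c^\infty$ densities and a Euclidean gauge. In the special groups where they apply, the earlier theorems allow rougher densities than ours. We do not settle the case of merely integrable densities, and we do not treat boundary conditions.

The proof uses only the invariance of the problem under left translations. Averaging a potential over translations of size $r$ changes the dual value by $O(r^2)$. This forces the velocity of the moving mass to be $O(r)$-close, in mean square, to a fixed vector field on balls of radius $r$. The balls are \emph{Riemannian}, not Carnot--Carath\'eodory, and this is what makes the estimate usable. It implies that two typical trajectories cannot change their mutual distance by many orders of magnitude, which rules out both obstructions.

Estimating difference quotients through a duality gap is an idea of Brenier \cite{Bre} and of Evans and Gomes \cite{EGo}; see also \cite{Sa}. The logarithmic control of trajectories comes from Crippa and De Lellis \cite{CDL}. The gain of a square root in a sum over scales is in the spirit of \cite{CJ,BJ}. The final reduction to rays is Sudakov's, as developed in \cite{Am,BC}.

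Section~\ref{s:prel} collects the notation, and Section~\ref{s:form} formulates the problem. Section~\ref{s:exi} contains the main estimate and the existence theorem. Uniqueness is proved in Section~\ref{s:uni}, and optimal maps are constructed in Section~\ref{s:maps}. Section~\ref{s:sand} treats growing sandpiles, and Section~\ref{s:ex} discusses the assumptions.

\section{Notation and preliminaries}\label{s:prel}

\textsl{General notation.}
Let $G$ be a connected Lie group of dimension $n$, with identity $e$, and fix a scalar product on its Lie algebra $\mathfrak g$. Densities refer to a left Haar measure $dx$. We also use a right Haar measure $\lambda$; each of the two has a smooth positive density with respect to the other. Sobolev regularity of compactly supported functions is understood in local charts.

We denote by $\delta$ the \emph{right}-invariant Riemannian distance and by $B_r(x)$ its balls. The number $|B_r|:=\lambda(B_r(x))$ does not depend on $x$, and is comparable with $r^n$ for $r\le1$. The letters $c,C$ denote positive constants that do not depend on the scale under consideration.

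\smallskip
\textsl{Convex geometry.}
Let $V\subseteq\mathfrak g$ be a subspace that generates $\mathfrak g$ as a Lie algebra. Let $K\subset V$ be a compact convex set of class $C^{1,1}$ with $0$ in its interior. We write $\rho$ for its gauge and $\rho^0(w):=\max_{p\in K}\pscal{w}{p}$. The functions
\[
H:=\tfrac12\rho^2,\qquad L:=\tfrac12(\rho^0)^2
\]
are convex conjugates, and $DH$ is Lipschitz, say with constant $\Lambda$. Choosing $p'=p+(w-DH(p))/\Lambda$ in the inequality $L(w)\ge\pscal{w}{p'}-H(p')$ gives
\begin{equation}\label{f:fenchel}
L(w)+H(p)-\pscal{w}{p}\ge\frac1{2\Lambda}\,|w-DH(p)|^2\qquad\forall\,w,p\in V .
\end{equation}
In particular, if $\rho^0(w)=1$, $p\in K$ and $\pscal{w}{p}=1$, then $\rho(p)=1$ and $w=D\rho(p)$.

\smallskip
\textsl{Curves.}
A Lipschitz curve $\gamma$ is \emph{horizontal} if its control $w_\gamma:=\gamma^{-1}\dot\gamma$ lies in $V$ almost everywhere. Its length is $\len(\gamma):=\int\rho^0(w_\gamma)\,dt$. The infimum $d(x,y)$ of the lengths of horizontal curves from $x$ to $y$ is a left-invariant, possibly asymmetric distance, with $d(x,y)\le Cd(y,x)$.

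By the Chow--Rashevskii theorem, $d$ is finite and induces the topology of $G$. Closed balls are compact, so any two points are joined by a curve of minimal length, which we call a \emph{geodesic}. It can be chosen in a Borel way. Curves are extended by constants outside their interval of definition, and are topologized by the endpoints of that interval and by uniform convergence.

The right-trivialized velocity of $\gamma'\gamma^{-1}$ is $\mathrm{Ad}_{\gamma'}(w_{\gamma'}-w_\gamma)$. Hence, for curves in a fixed compact set,
\begin{equation}\label{f:sep}
\Big|\frac{d}{dt}\,\delta(\gamma(t),\gamma'(t))\Big|\le C\,|w_\gamma(t)-w_{\gamma'}(t)|\qquad\text{for a.e. }t .
\end{equation}

\smallskip
\textsl{Functions.}
The horizontal gradient $X\psi\in V$ is defined by
\[
\pscal{X\psi(x)}{w}=\frac{d}{ds}\Big|_{s=0}\psi(x\exp sw),\qquad w\in V,
\]
in the sense of distributions when $\psi$ is not smooth. Let
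\[
\Lip:=\{u\colon G\to\R:\ u(y)-u(x)\le d(x,y)\ \ \forall\,x,y\}.
\]
Taking difference quotients along $s\mapsto x\exp sw$, we see that $Xu\in K$ a.e.\ for every $u\in\Lip$. The truncation
\begin{equation}\label{f:trunc}
u_R(x):=\min\big\{(R-d(x,e))_+,\ \max\{u(x),\,-(R-d(e,x))_+\}\big\}
\end{equation}
belongs to $\Lip$ and has compact support. It equals $u$ on any given compact set when $R$ is large.

Fix an even probability density $\eta\in C_c^\infty(\mathfrak g)$ that is positive on $\{|Y|\le2\}$, and set
\[
\psi^r(x):=\int_{\mathfrak g}\psi(\exp(rY)\,x)\,\eta(Y)\,dY .
\]

\begin{lemma}\label{l:moll}
There is $k_0\in\mathbb N$ such that the following hold for $0<r\le2^{-k_0}$.
\begin{itemize}
\item[(i)] If $\psi\in L^1_{loc}$, then $\psi^r$ is smooth and $X(\psi^r)=(X\psi)^r$. If $u\in\Lip$, then $u^r\in\Lip$.
\item[(ii)] If $\psi\ge0$, then $\psi^r(x)\ge c\,|B_r|^{-1}\int_{B_r(x)}\psi\,d\lambda$.
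\item[(iii)] The map $\psi\mapsto\psi^r$ is a self-adjoint contraction of $L^2(G,dx)$.
\item[(iv)] If $f\in W^{2,1}$ has compact support, then $\|f-f^r\|_{L^1}\le Cr^2$.
\end{itemize}
\end{lemma}

\begin{proof}
For small $r$ we have $\psi^r(x)=\int\psi(z)\kappa_r(zx^{-1})\,d\lambda(z)$, with $\kappa_r\in C_c^\infty$ nonnegative and $\kappa_r\ge c/|B_r|$ on $B_r(e)$. Together with the left invariance of $X$ and $d$, this gives (i) and (ii). Property (iii) holds because $dx$ is left-invariant and $\eta$ is even. Finally, Taylor's formula along $s\mapsto\exp(sY)x$ gives
\[
\|f(\exp(rY)\,\cdot)+f(\exp(-rY)\,\cdot)-2f\|_{L^1}\le Cr^2|Y|^2 ,
\]
and (iv) follows by averaging in $Y$.
\end{proof}

\textsl{Fluxes.}
Let $f\in L^1$ have compact support and zero mean. A \emph{flux} for $f$ is a finite $V$-valued measure $\sigma$ such that
\begin{equation}\label{f:flux}
\int\pscal{X\psi}{d\sigma}=\int f\psi\,dx\qquad\forall\,\psi\in C_c^\infty(G).
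\end{equation}
If $\sigma\in L^1$, then \eqref{f:flux} also holds for $\psi=u\in\Lip$. To see this, test with $(u_R)^r$, and let $r\to0$ and then $R\to\infty$, using dominated convergence.

To a measure $\Pi$ on horizontal curves we associate the measures $\sigma_\Pi$ and $m_\Pi$ given by
\[
\int\pscal{\Psi}{d\sigma_\Pi}=\iint\pscal{\Psi(\gamma)}{w_\gamma}\,dt\,d\Pi,\qquad
\int\psi\,dm_\Pi=\iint\psi(\gamma)\,\rho^0(w_\gamma)\,dt\,d\Pi .
\]

\begin{teor}\label{t:smirnov}
For every flux $\sigma$ there is a finite measure $\Pi$ on nonconstant horizontal curves, whose initial and final points have laws $f^-dx$ and $f^+dx$, such that
\[
\int\rho^0(\sigma)=\int\len(\gamma)\,d\Pi+\int\rho^0(\sigma-\sigma_\Pi).
\]
\end{teor}

\begin{proof}
Regard $\sigma$ as a normal $1$-current for the complete left-invariant Riemannian metric. By Smirnov's theorem \cite{Sm}, in the version for complete metric spaces \cite{PS}, it is the sum of a cycle and of a superposition of arcs, with no cancellation of mass or of boundary. The absence of cancellation means that the cycle, and the velocities of almost all arcs, point in the direction $d\sigma/d|\sigma|$. So the arcs are horizontal and the $\rho^0$-masses add up.
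\end{proof}

\section{Formulation of the problem}\label{s:form}

Our assumptions are the following.
\begin{itemize}
\item[(H1)] $G$ is a connected Lie group and $V$ generates $\mathfrak g$.
\item[(H2)] $K\subset V$ is compact, convex, of class $C^{1,1}$, with $0$ in its interior.
\item[(H3)] $f\in L^1(G)$ has compact support and zero mean.
\item[(H4)] $f\in W^{2,1}$.
\end{itemize}
Conditions (H1) and (H2) are in force throughout.

\begin{dhef}
A pair $(u,v)\in\Lip\times L^1(G)$ is a \emph{solution} to \eqref{f:MK} if $v\ge0$, $(1-\rho(Xu))v=0$ a.e., and $vD\rho(Xu)\,dx$ is a flux for $f$.
\end{dhef}

Set
\[
\W:=\max_{u\in\Lip}\int fu\,dx ,
\]
and call any maximizer a \emph{potential}. By Kantorovich duality \cite[Ch.~5]{Vi}, $\W$ is the least cost, for the distance $d$, of a transport plan from $\mu$ to $\nu$. Here $\mu,\nu$ are any compactly supported nonnegative measures with $\nu-\mu=f\,dx$. A flux is \emph{optimal} if $\int\rho^0(\sigma)=\W$.

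An \emph{optimal family} is a finite measure $\Pi$ on nonconstant unit-speed geodesics $\gamma\colon[0,\ell_\gamma]\to G$ with two properties:
\begin{itemize}
\item[-] the laws of $\gamma(\ell_\gamma)$ and of $\gamma(0)$ are absolutely continuous, have compact support, and differ by $f\,dx$;
\item[-] $\int\ell_\gamma\,d\Pi=\W$.
\end{itemize}
One is obtained by lifting an optimal plan from $f^-dx$ to $f^+dx$. If $u$ is a potential, then $\Pi$-a.e.\ curve satisfies $u(\gamma(t))=u(\gamma(0))+t$.

\begin{lemma}\label{l:equiv}
Assume {\rm(H3)}.
\begin{itemize}
\item[(i)] Every flux satisfies $\int\rho^0(\sigma)\ge\W$. The optimal fluxes are exactly the measures $\sigma_\Pi$ with $\Pi$ an optimal family, and $\rho^0(\sigma_\Pi)=m_\Pi$.
\item[(ii)] If $(u,v)$ is a solution, then $u$ is a potential and $\sigma=vD\rho(Xu)$ is an optimal flux, with $\rho^0(\sigma)=v$.
\item[(iii)] If $\sigma\in L^1$ is an optimal flux and $u$ is a potential, then $(u,\rho^0(\sigma))$ is a solution, and $\sigma=\rho^0(\sigma)D\rho(Xu)$.
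\end{itemize}
\end{lemma}

\begin{proof}
The length of a curve is at least the increment of a potential along it. So Theorem~\ref{t:smirnov} gives the inequality in (i). Equality forces $\sigma=\sigma_\Pi$, with $\Pi$ an optimal family after reparametrization. Conversely, for an optimal family, $\sigma_\Pi$ is a flux, $\rho^0(\sigma_\Pi)\le m_\Pi$, and $m_\Pi$ has mass $\W$. This proves (i).

In (ii), testing with $u$ gives $\W\le\int\rho^0(\sigma)=\int v=\int fu\le\W$. In (iii), it gives $\int\pscal{\sigma}{Xu}=\int\rho^0(\sigma)$. Hence $\pscal{\sigma}{Xu}=\rho^0(\sigma)$ a.e., and the observation following \eqref{f:fenchel} applies.
\end{proof}

The regularity of $f$ is used only through the following weaker condition, which we shall also need in Section~\ref{s:sand}.
\begin{itemize}
\item[(H4$'$)] There is a potential $u$ for which the numbers $\theta_k:=4^k\int f\,(u-u^{2^{-k}})\,dx$ satisfy
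\[
\liminf_{m\to\infty}\frac1m\sum_{k=k_0}^m\theta_k<\infty .
\]
\end{itemize}
Note that $\theta_k\ge0$, since $u^r\in\Lip$. Under (H4) the sequence $\theta_k$ is bounded. Indeed $\int f(u-u^r)=\int u(f-f^r)$, the function $u$ is locally bounded, and Lemma~\ref{l:moll}(iv) applies.

\section{Existence of solutions}\label{s:exi}

The aim of this section is the following theorem.

\begin{teor}\label{t:exi}
Assume {\rm(H3)} and {\rm(H4$'$)}. Then every optimal flux is absolutely continuous, and \eqref{f:MK} has a solution. For every optimal family $\Pi$, the laws of the initial and final points are absolutely continuous with respect to $m_\Pi$.
\end{teor}

We first prove a statement about curves that makes no reference to optimality. Let $\Pi$ be a finite Borel measure on horizontal curves $\gamma\colon I_\gamma\to G$. We assume that the $I_\gamma$ are compact intervals of bounded length, and that the curves lie in a fixed compact set. Given a bounded Borel field $b\colon\R\times G\to V$, define
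\begin{gather*}
g_k(\gamma,t):=\frac{2^k}{|B_{2^{-k}}|}\int_{B_{2^{-k}}(\gamma(t))}|w_\gamma(t)-b(t,z)|\,d\lambda(z),\\
E_k:=\int\!\!\int_{I_\gamma}g_k(\gamma,t)^2\,dt\,d\Pi(\gamma).
\end{gather*}

\begin{prop}\label{p:main}
Assume that $\liminf_{m}\frac1m\sum_{k=k_0}^mE_k<\infty$.
\begin{itemize}
\item[(i)] {\rm(No branching.)} There is a set $\Gamma$ of full $\Pi$-measure with the following property. If $\gamma,\gamma'\in\Gamma$ agree at one time in $I_\gamma\cap I_{\gamma'}$, then they agree on all of $I_\gamma\cap I_{\gamma'}$.
\item[(ii)] {\rm(No concentration.)} Suppose that $I_\gamma=[0,\ell_\gamma]$. Let $\mu_t$ be the image under $\gamma\mapsto\gamma(t)$ of the restriction of $\Pi$ to $\{\ell_\gamma\ge t\}$. If $\mu_0$ is absolutely continuous, then so is every $\mu_t$, and the densities are uniformly integrable.
\end{itemize}
\end{prop}

\begin{proof}
\textsl{Step 1: good ranges of scales.}
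Fix a number $A$ larger than the lower limit in the statement. Call a pair of integers $(i,J)$, with $i\ge k_0$ and $J\ge1$, \emph{good} if
\[
\sum_{k=i}^{i+J-1}E_k\le AJ .
\]
For each $J$ there are good pairs with $i$ arbitrarily large, since otherwise the lower limit would be at least $A$. Put
\[
S_{i,J}(\gamma):=\int_{I_\gamma}\ \max_{i\le k<i+J}g_k(\gamma,t)\,dt .
\]
The maximum is at most $(\sum_kg_k^2)^{1/2}$. So, for a good pair, the Cauchy--Schwarz inequality gives
\begin{equation}\label{f:sqrt}
\int S_{i,J}\,d\Pi\le C\sqrt J .
\end{equation}

\textsl{Step 2: two trajectories.}
Take two curves $\gamma,\gamma'$, and set $\Delta(t):=\delta(\gamma(t),\gamma'(t))$ on $I_\gamma\cap I_{\gamma'}$. Suppose that $2^{-k-2}\le\Delta(t)\le2^{-k-1}$. Then the ball $B_{2^{-k-1}}(\gamma(t))$ lies in both $B_{2^{-k}}(\gamma(t))$ and $B_{2^{-k}}(\gamma'(t))$. Average over this ball the inequality
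\[
|w_\gamma-w_{\gamma'}|\le|w_\gamma-b(t,z)|+|w_{\gamma'}-b(t,z)| .
\]
Together with \eqref{f:sep}, this yields
\[
|\dot\Delta(t)|\le C_1\,\Delta(t)\,\big(g_k(\gamma,t)+g_k(\gamma',t)\big).
\]
If $\Delta$ takes both a value $\le2^{-i-J-1}$ and a value $\ge2^{-i-1}$, there is an interval on which it passes from one threshold to the other while staying between them. Integrating $|\dot\Delta|/\Delta$ over that interval, we get
\[
J\log2\le C_1\big(S_{i,J}(\gamma)+S_{i,J}(\gamma')\big).
\]
Therefore the set $\Gamma_{i,J}:=\{\gamma:\ 2C_1S_{i,J}(\gamma)<J\log2\}$ has the property that
\begin{equation}\label{f:star}
\gamma,\gamma'\in\Gamma_{i,J},\quad\min\Delta\le2^{-i-J-1}\quad\Longrightarrow\quad\max\Delta<2^{-i-1}.
\end{equation}
For a good pair, \eqref{f:sqrt} and Chebyshev's inequality give
\begin{equation}\label{f:bad}
\Pi(\Gamma_{i,J}^c)\le C/\sqrt J .
\end{equation}

\textsl{Step 3: proof of} (i).
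Choose good pairs $(i_l,l^4)$ with $i_l\ge l$. By \eqref{f:bad} and the Borel--Cantelli lemma, the set $\Gamma:=\liminf_l\Gamma_{i_l,l^4}$ has full measure. If $\gamma,\gamma'\in\Gamma$ and $\min\Delta=0$, then \eqref{f:star} gives $\max\Delta<2^{-l-1}$ for all large $l$. Hence $\Delta\equiv0$.

\textsl{Step 4: proof of} (ii).
Fix $M>0$, and discard the curves that start where $d\mu_0/d\lambda>M$. Their total measure $\omega(M)$ tends to $0$ as $M\to\infty$. Fix $t$ and a good pair $(i,J)$, and discard also the curves outside $\Gamma_{i,J}$. Let $\mu^i\le\mu_t$ be the part of $\mu_t$ carried by the remaining curves.

Set $r:=2^{-i-J-2}$. By \eqref{f:star}, the remaining curves that are in a given ball $B_r(x)$ at time $t$ all start in a single ball of radius $2^{J+1}r$. Hence
\[
\mu^i(B_r(x))\le CM2^{nJ}|B_r|\qquad\forall\,x\in G .
\]
By Fubini's theorem, every nonnegative $\psi\in C_c(G)$ then satisfies
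\[
\int\psi\,d\mu^i=\frac1{|B_r|}\int\!\!\int_{B_r(x)}\psi\,d\mu^i\,d\lambda(x)\le CM2^{nJ}\int\sup_{B_r(x)}\psi\ d\lambda(x).
\]
Keep $J$ fixed and let $i\to\infty$ along good pairs. Any weak limit $\mu^\infty$ of the $\mu^i$ satisfies $\mu^\infty\le CM2^{nJ}\lambda$ and $\mu^\infty\le\mu_t$. By \eqref{f:bad}, the measure $\mu_t-\mu^\infty$ has mass at most $\omega(M)+C/\sqrt J$. Thus, for every Borel set $E$,
\[
\mu_t(E)\le CM2^{nJ}\lambda(E)+\omega(M)+C/\sqrt J .
\]
The constants do not depend on $t$, $M$ or $J$, so (ii) follows.
\end{proof}

The next lemma bounds $E_k$ by a duality gap. In it, $\phi^r$ denotes the average in the space variable.

\begin{lemma}\label{l:gap}
Let $\phi\colon[0,T]\times G\to\R$ be Lipschitz with respect to $|t-s|+d(x,y)$, and assume that
\begin{equation}\label{f:sub}
\phi(t+s,y)-\phi(t,x)\le\frac{d(x,y)^2}{2s}\qquad(0\le t<t+s\le T).
\end{equation}
Let $b$ be a bounded Borel representative of $DH(X\phi)$, and let $r=2^{-k}$ with $k\ge k_0$. Then every horizontal curve $\gamma\colon[0,\ell]\to G$, $\ell\le T$, satisfies
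\[
c\,r^2\int_0^\ell g_k(\gamma,t)^2\,dt\le\int_0^\ell L(w_\gamma)\,dt-\phi^r(\ell,\gamma(\ell))+\phi^r(0,\gamma(0)).
\]
\end{lemma}

\begin{proof}
The distributional derivatives $\partial_t\phi$ and $X\phi$ are bounded functions. Take $y=x\exp sw$ in \eqref{f:sub} and let $s\to0$. This gives $\partial_t\phi+\pscal{w}{X\phi}\le L(w)$ a.e., for each $w\in V$. Using a countable dense set of $w$, we get $\partial_t\phi\le-H(X\phi)$ a.e. By \eqref{f:fenchel}, for a.e.\ $(t,z)$ and all $w\in V$,
\begin{equation}\label{f:point}
\partial_t\phi(t,z)+\pscal{w}{X\phi(t,z)}\le L(w)-c\,|w-b(t,z)|^2 .
\end{equation}

Now $\phi^r(t,\gamma(t))=\int\phi(t,z)\,\kappa_r(z\gamma(t)^{-1})\,d\lambda(z)$. Both factors are Lipschitz functions of $t$ with values in $L^2_{loc}$, and the second is supported in a fixed compact set. So the product rule and Lemma~\ref{l:moll}(i) give, for a.e.\ $t$,
\[
\frac d{dt}\phi^r(t,\gamma(t))=(\partial_t\phi)^r(t,\gamma(t))+\pscal{w_\gamma(t)}{(X\phi)^r(t,\gamma(t))}.
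\]
By \eqref{f:point}, Lemma~\ref{l:moll}(ii) and Jensen's inequality, the right-hand side is at most $L(w_\gamma(t))-c\,r^2g_k(\gamma,t)^2$. Integration in $t$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exi}]
Let $\Pi$ be an optimal family and let $u$ be as in (H4$'$). The function $\phi(t,x):=u(x)-t/2$ satisfies \eqref{f:sub}. The corresponding field $b=DH(Xu)$ does not depend on time. Since $L(w_\gamma)=1/2$, Lemma~\ref{l:gap} gives, with $r=2^{-k}$,
\begin{equation}\label{f:Ek}
c\,r^2E_k\le\int\big[\ell_\gamma-u^r(\gamma(\ell_\gamma))+u^r(\gamma(0))\big]\,d\Pi=\int f\,(u-u^r)\,dx=r^2\theta_k .
\end{equation}
Hence Proposition~\ref{p:main} applies, and $m_\Pi=\int_0^\infty\mu_t\,dt$ is absolutely continuous. The first two assertions now follow from Lemma~\ref{l:equiv}.

Let $E$ be a Borel set with $m_\Pi(E)=0$, so that $\mu_t(E)=0$ for a.e.\ $t$. As $t\to0$ we have $\mu_t\to\mu_0$ weakly as measures. By uniform integrability, the densities converge weakly in $L^1$. Therefore $\mu_0(E)=0$. For the final points, reverse the curves and replace $b$ by $-b$.
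\end{proof}

\section{Uniqueness of the solutions}\label{s:uni}

We now assemble the curves of an optimal family into disjoint transport rays.

\begin{lemma}\label{l:rays}
Assume {\rm(H3)}, and let $u$ be as in {\rm(H4$'$)}. For every optimal family $\Pi$ there are a $\sigma$-compact set $\T\subseteq G$ and a Borel map $q\colon\T\to\T$ with the following properties.
\begin{itemize}
\item[(i)] $\Pi$-a.e.\ curve is contained in a fibre of $q$.
\item[(ii)] The function $u$ maps each fibre bijectively onto an interval.
\item[(iii)] If $q(x)=q(y)$ and $u(x)\le u(y)$, then $d(x,y)=u(y)-u(x)$.
\end{itemize}
\end{lemma}

We call the fibres of $q$ \emph{transport rays}.

\begin{proof}
Shift the parameter of each curve so that $u(\gamma(t))=t$. Since $b$ does not depend on time, the numbers $E_k$ in \eqref{f:Ek} are unchanged. Two curves can now meet only at the same time. By Proposition~\ref{p:main}(i) and inner regularity, there is a $\sigma$-compact set $\Gamma$ of full measure such that any two of its curves that meet coincide on $I_\gamma\cap I_{\gamma'}$.

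Let $\T$ be the union of these curves. Declare two points of $\T$ equivalent if they are joined by a finite chain of curves of $\Gamma$, in which consecutive curves meet.

We claim that the curves of a chain glue into a single curve. Suppose that $\gamma_1,\dots,\gamma_j$ glue into $\beta\colon I\to G$, and that $\gamma\in\Gamma$ meets $\beta$. The interval $I\cap I_\gamma$ is covered by the finitely many closed intervals $I_{\gamma_i}\cap I_\gamma$. On each of them, $\beta$ and $\gamma$ agree either everywhere or nowhere. So the set where they agree and the set where they differ are both closed. By connectedness they agree on $I\cap I_\gamma$, and the claim follows by induction.

The glued curve has unit speed and $u(\beta(t))=t$, so it is a geodesic. Hence the equivalence classes satisfy (i)--(iii).

The equivalence relation is $\sigma$-compact, being a countable union of compositions of $\sigma$-compact relations. Enumerate the rationals as $s_1,s_2,\dots$. The union $\T_j$ of the classes that meet $\{u=s_j\}$ is $\sigma$-compact, and these sets cover $\T$. For $x\in\T_j\setminus\bigcup_{i<j}\T_i$, let $q(x)$ be the point equivalent to $x$ at which $u=s_j$. The map $q$ has a Borel graph, so it is Borel.
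\end{proof}

\begin{teor}[Uniqueness]\label{t:uni}
Under {\rm(H3)} and {\rm(H4$'$)} there is exactly one optimal flux.
\end{teor}

\begin{proof}
Let $\Pi_1,\Pi_2$ be optimal families, and apply Lemma~\ref{l:rays} to $\frac12(\Pi_1+\Pi_2)$. Let $A\subseteq\T$ be Borel and $s\in\R$. Along almost every curve, $q$ is constant and $u$ grows at unit rate. Therefore
\begin{align*}
m_{\Pi_i}\big(\{q\in A,\ u\le s\}\big)
&=\int_{\{q(\gamma(0))\in A\}}\big[\min\{u(\gamma(\ell_\gamma)),s\}-\min\{u(\gamma(0)),s\}\big]\,d\Pi_i\\
&=\int_{\{q\in A\}}\min\{u,s\}\,f\,dx .
\end{align*}
The last expression does not depend on $i$. The sets on the left are closed under intersection. They generate the Borel subsets of $\T$, because $(q,u)$ is an injective Borel map. Hence $m_{\Pi_1}=m_{\Pi_2}$.

By Theorem~\ref{t:exi} this measure has a density $v$. By Lemma~\ref{l:equiv}(i) and (iii), both $\sigma_{\Pi_1}$ and $\sigma_{\Pi_2}$ equal $vD\rho(Xu)\,dx$.
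\end{proof}

Lemma~\ref{l:equiv} and Theorems~\ref{t:exi} and~\ref{t:uni} together describe all solutions.

\begin{cor}\label{c:sum}
Assume {\rm(H1)--(H3)}, and either {\rm(H4)} or {\rm(H4$'$)}. There is a compactly supported function $v_f\in L^1(G)$ with the following properties.
\begin{itemize}
\item[(i)] The solutions to \eqref{f:MK} are exactly the pairs $(u,v_f)$, where $u$ is a potential.
\item[(ii)] The measure $v_fD\rho(Xu)\,dx$ does not depend on the potential $u$. It is the only minimizer of $\int\rho^0(\sigma)$ among all fluxes for $f$.
\item[(iii)] $v_f>0$ almost everywhere on $\{f\ne0\}$.
\end{itemize}
\end{cor}

\section{Optimal maps}\label{s:maps}

In this section $\mu$ and $\nu$ are compactly supported, absolutely continuous probability measures on $G$.

\begin{teor}[Distance cost]\label{t:monge}
If the density $f$ of $\nu-\mu$ belongs to $W^{2,1}$, then there is a Borel map $T$ such that $T_\sharp\mu=\nu$ and
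\[
\int d(x,T(x))\,d\mu=\min_\pi\int d(x,y)\,d\pi ,
\]
where $\pi$ ranges over all plans with marginals $\mu$ and $\nu$.
\end{teor}

\begin{proof}
Let $\pi$ be an optimal plan, and lift its off-diagonal part to an optimal family $\Pi$. Let $u$, $\T$, $q$ be as in Lemma~\ref{l:rays}, and put $S:=\T\cap\{v_f>0\}$. The measure $m_\Pi=v_f\,dx$ is concentrated on $S$. By Theorem~\ref{t:exi}, so is the law of the initial points of $\Pi$. Hence $\pi$ does not move the mass lying outside $S$, and there we set $T(x):=x$.

The restriction $\pi'$ of $\pi$ to $S\times G$ is concentrated on pairs with $q(x)=q(y)$ and $u(x)\le u(y)$. Disintegrate it with respect to $\alpha=q(x)$, and let $\mu_\alpha,\nu_\alpha$ be the marginals of the conditional plans.

The conditional measures of $m_\Pi$ on the rays have no atoms, because they are superpositions of arclength measures. The first marginal $\mu\lfloor S$ of $\pi'$ is absolutely continuous with respect to $m_\Pi$. So almost every $\mu_\alpha$ has no atoms either.

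For $x\in S$ and $\alpha=q(x)$, define $T(x)$ by monotone rearrangement:
\[
q(T(x))=\alpha,\qquad u(T(x))=\inf\big\{s:\ \nu_\alpha(\{u\le s\})\ge\mu_\alpha(\{u\le u(x)\})\big\}.
\]
This determines a Borel map $\mu$-a.e.\ on $S$, and $T_\sharp\mu_\alpha=\nu_\alpha$. Hence $T_\sharp\mu=\nu$.

Since $\pi'$ does not decrease $u$, we have $\nu_\alpha(\{u\le s\})\le\mu_\alpha(\{u\le s\})$ for every $s$. Therefore $u(T(x))\ge u(x)$ for $\mu$-a.e.\ $x$. By Lemma~\ref{l:rays}(iii), the cost of $T$ is
\[
\int(u\circ T-u)\,d\mu=\int fu\,dx=\W .\qedhere
\]
\end{proof}

\begin{teor}[Quadratic cost]\label{t:bren}
Assume that the densities of $\mu$ and $\nu$ belong to $W^{2,1}$.
\begin{itemize}
\item[(i)] There is a unique optimal plan for the cost $d^2/2$. It is induced by a map $T$, which is injective outside a $\mu$-null set.
\item[(ii)] For $\mu$-a.e.\ $x$ there is a unique constant-speed geodesic $\gamma_x\colon[0,1]\to G$ from $x$ to $T(x)$.
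\item[(iii)] For every $t\in[0,1]$, the image of $\mu$ under $x\mapsto\gamma_x(t)$ is absolutely continuous.
\end{itemize}
\end{teor}

\begin{proof}
Let $\W_2$ be the optimal cost. By duality \cite[Ch.~5]{Vi}, there are continuous functions $\psi_0$ on $\spt\mu$ and $\psi_1$ on $\spt\nu$ such that
\[
\psi_1(y)-\psi_0(x)\le\tfrac12d(x,y)^2,\qquad\int\psi_1\,d\nu-\int\psi_0\,d\mu=\W_2 .
\]
For $x,z\in G$ and $0<t\le1$, define
\begin{gather*}
\phi(0,x):=\max\Big\{\min\psi_0,\ \max_{y\in\spt\nu}\big[\psi_1(y)-\tfrac12d(x,y)^2\big]\Big\},\\
\phi(t,z):=\min_{x\in G}\Big[\phi(0,x)+\frac{d(x,z)^2}{2t}\Big].
\end{gather*}
The function $\phi(0,\cdot)$ is Lipschitz for $d$ and is constant outside a compact set. So the minimum is attained at a point with $d(x,z)\le Ct$. It follows, as usual for the Hopf--Lax formula in a geodesic space, that $\phi$ is bounded and Lipschitz on $[0,1]\times G$. The triangle inequality gives \eqref{f:sub}. Moreover $\phi(0,\cdot)\le\psi_0$ on $\spt\mu$ and $\phi(1,\cdot)\ge\psi_1$ on $\spt\nu$. Thus
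\[
\int\phi(1,\cdot)\,d\nu-\int\phi(0,\cdot)\,d\mu\ge\W_2 .
\]

Let $\Pi$ be a probability measure on constant-speed geodesics $[0,1]\to G$ whose endpoints are distributed according to an optimal plan. Every optimal plan has such a lift, and $\iint L(w_\gamma)\,dt\,d\Pi=\W_2$. Let $f_0,f_1$ be the densities of $\mu,\nu$. By Lemmas~\ref{l:gap} and~\ref{l:moll}(iv), with $r=2^{-k}$,
\begin{align*}
c\,r^2E_k&\le\W_2-\int\phi^r(1,\cdot)\,d\nu+\int\phi^r(0,\cdot)\,d\mu\\
&\le\|\phi\|_\infty\big(\|f_1-f_1^r\|_{L^1}+\|f_0-f_0^r\|_{L^1}\big)\le Cr^2 .
\end{align*}
By Proposition~\ref{p:main}(i), $\Pi$ is concentrated on a set on which every evaluation map $\gamma\mapsto\gamma(t)$ is injective.

The same holds for the average of two such lifts. Both have initial law $\mu$, so they coincide. Hence the lift is unique, and it is the image of $\mu$ under a map $x\mapsto\gamma_x$. This proves (i), with $T(x)=\gamma_x(1)$.

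If (ii) failed on a set of positive measure, a measurable choice of a second geodesic on that set would produce a different lift. Finally, (iii) is Proposition~\ref{p:main}(ii).
\end{proof}

\section{Application to sandpiles}\label{s:sand}

Consider the model of \cite{AEW,Pr} for a pile growing on the empty table $G$. Let the source $F\ge0$ be bounded, compactly supported and of class $W^{2,1}$. The set $\mathcal K:=\Lip\cap L^2(G)$ is closed and convex in $L^2$. By \cite[Ch.~III]{Brz}, there is a unique $u\in H^1(0,T;L^2)$ with $u(0)=0$, $u(t)\in\mathcal K$ and
\begin{equation}\label{f:VI}
\int(F-\partial_tu)(z-u)\,dx\le0\qquad\forall\,z\in\mathcal K,\ \text{for a.e. }t .
\end{equation}
We have no reason to expect the effective source $F-\partial_tu$ to satisfy (H4). Nevertheless, the rolling layer is well defined.

\begin{teor}
For a.e.\ $t\in(0,T)$ there is a unique nonnegative $v(t)\in L^1(G)$ such that $(1-\rho(Xu(t)))\,v(t)=0$ a.e.\ and
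\[
\partial_tu(t)-\dive\big(v(t)\,D\rho(Xu(t))\big)=F
\]
in the weak sense of \eqref{f:flux}.
\end{teor}

\begin{proof}
Let $\bar u(t,x):=\big(t\|F\|_\infty-\min_{y\in\spt F}d(x,y)\big)_+$. Then $\bar u(t)\in\mathcal K$ and $\partial_t\bar u\ge F$. Taking $z=\min\{u,\bar u\}$ and $z=u_+$ in \eqref{f:VI}, we see that the $L^2$ norms of $(u-\bar u)_+$ and $u_-$ do not increase. So $0\le u\le\bar u$, and $f_t:=F-\partial_tu(t)$ is supported in a fixed compact set.

By \eqref{f:trunc}, inequality \eqref{f:VI} extends to every $z\in\Lip$. Hence $f_t$ has zero mean, and $u(t)$ is a potential for $f_t$. By Lemma~\ref{l:moll}(iii) and (iv),
\begin{align*}
\int_0^T\!\!\int f_t\,(u-u^r)\,dx\,dt
&=\int_0^T\!\!\int(F-F^r)\,u\,dx\,dt-\frac12\int u(T)\big(u(T)-u^r(T)\big)\,dx\\
&\le Cr^2 .
\end{align*}
Thus $\int_0^T\theta_k(t)\,dt\le C$ for every $k\ge k_0$. Fatou's lemma shows that $f_t$ satisfies (H4$'$) for a.e.\ $t$, and Corollary~\ref{c:sum} applies.
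\end{proof}

\section{Examples}\label{s:ex}

\begin{ehse}
Some smoothness of $K$ is necessary. Let $G=V=\R^2$ and $K=[-1,1]^2$, so that $\rho^0$ is the $\ell^1$ norm. Let $\mu$ have a smooth density supported in $[0,1]^2$, and let $\nu$ be its translate by $(3,3)$. The function $u(x)=x_1+x_2$ is a potential, and it grows at unit rate along every path with nondecreasing coordinates. Translating the mass gives an integrable optimal flux. Routing all of it through the segment from $(1,1)$ to $(3,3)$ gives another optimal flux, which has a singular part.
\end{ehse}

\begin{ehse}
Condition (H2) does not prevent individual geodesics from branching. It allows $K$ to have flat faces, so that $\rho^0$ is strictly convex but not differentiable. For such norms, geodesics branch and the measure contraction property fails already in the Heisenberg group \cite{MaR}. Our theorems apply to these spaces too.
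\end{ehse}

The estimate \eqref{f:Ek} uses the regularity of the data at both ends of the transport. It therefore gives no information on the geodesics issuing from a single point or from a boundary. We do not know whether Theorems~\ref{t:monge} and~\ref{t:bren} hold in every Carnot group for arbitrary absolutely continuous marginals.

\end{document}
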